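\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\qedsymbol}{$\bullet$}

\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\cR{{\mathcal R}}
\def\cA{{\mathcal A}}
\def\cW{{\mathcal W}}
\def\Id{\,\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ddt}{\frac{d}{dt}}

\title[Global regularity for a compressible thermal fluid]{\bf Global regularity for a three-dimensional compressible fluid whose viscosity depends only on temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

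\begin{document}

\begin{abstract}
We study the compressible Navier-Stokes-Fourier system on the three-dimensional torus, with Newtonian stress, pressure $a\rho\theta+b\rho^\gamma$ and constant conductivity. The viscosity coefficients are fixed multiples of $\theta^\alpha$ and do not depend on the density. For $1/3<\alpha<1/2$ we prove that smooth data of any size, with positive density and temperature, give rise to a unique global smooth solution. The ratio of the two viscosities and the exponent $\gamma$ must exceed thresholds that are independent of the data.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Friction heats a fluid, and a hotter gas is more viscous. Tarfulea \cite{Tar} proposed that this feedback can prevent singularities. He proved weighted enstrophy bounds for two model problems: an incompressible one, under a Muckenhoupt hypothesis on the temperature, and a Burgers-type one with neither density nor pressure. We show that the feedback gives global regularity for the compressible Navier-Stokes-Fourier system itself,
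\begin{align}
&\partial_t\rho+\dv(\rho u)=0\ ,\label{mass}\\
&\rho\dot u=\dv\sigma\ ,\qquad \sigma=\mu(2D+\lambda e\Id)-(p+P)\Id\ ,\label{mom}\\
&\rho\dot\theta-\Delta\theta=\mu Q-pe\ ,\qquad Q=2|D|^2+\lambda e^2\ ,\label{heat}
\end{align}
on $\TT^3=\RR^3/\mathbb Z^3$. Here $\rho$ is the density, $u$ is the velocity and $\theta$ is the temperature (called $\theta^2$ in \cite{Tar}). A dot denotes $\partial_t+u\cdot\nabla$, $D$ is the symmetric part of $\nabla u$, and $e=\dv u$. The shear viscosity, the thermal pressure and the elastic pressure are
\begin{equation}
\mu=\theta^\alpha\ ,\qquad p=a\rho\theta\ ,\qquad P=b\rho^\gamma\ ,\label{laws}
\end{equation}
and $a,b,\lambda$ are positive constants. We have set the specific heat, the conductivity and the coefficient of $\theta^\alpha$ equal to one. Any positive values can be reduced to these by a change of units that preserves $\alpha$, $\lambda$ and $\gamma$.

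Pressure laws of this form, with viscosities depending on temperature alone, are the setting of Feireisl's theory of weak solutions \cite{F1,F2}, under other growth conditions on the transport coefficients. Smooth heat-conducting flows are known to be global for small data \cite{MN} and in one dimension \cite{KS}. For large data without symmetry in higher dimensions, the results we know of use an additional mechanism. In two dimensions, a bulk viscosity that grows with the density suffices. This is due to Vaigant and Kazhikhov \cite{VK} for barotropic flow, and Lei and Song \cite{LS} recently treated heat-conducting flow. In three dimensions there are results with capillarity and density-dependent viscosity \cite{HMZ}. One can also take the bulk viscosity large in terms of the data, if the limiting incompressible flow is regular \cite{DM}. In the opposite direction, three-dimensional gases with constant viscosity can implode \cite{MRRS,GH}.

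\begin{theorem}[Global regularity]\label{thm-global}
Let $1/3<\alpha<1/2$. There is a constant $\Lambda=\Lambda(\alpha)\geq1$ such that the following holds whenever
\begin{equation}
\lambda\geq\Lambda\qquad\text{and}\qquad\gamma\geq\Lambda\sqrt\lambda\ .\label{cond}
\end{equation}
For all $a,b>0$ and all $(\rho_0,u_0,\theta_0)\in C^\infty(\TT^3)$ with $\rho_0,\theta_0>0$, the system \eqref{mass}--\eqref{laws} has a unique solution in $C^\infty(\TT^3\times[0,\infty))$ with these initial data and with $\rho,\theta>0$.
\end{theorem}

No smallness or symmetry is assumed, and \eqref{cond} is a condition on the fluid alone. To our knowledge, this is the first such result for a three-dimensional compressible Newtonian fluid with viscosities independent of the density. It is a consequence of the following bound.

\begin{theorem}[Bound for classical solutions]\label{thm-bound}
Under the hypotheses of Theorem \ref{thm-global}, for every $T_0<\infty$ there is $C_0$, depending only on $T_0$, the parameters and the data, such that every smooth solution on $\TT^3\times[0,T]$ with $\rho,\theta>0$ and $T\leq T_0$ satisfies
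$$C_0^{-1}\leq\rho,\theta\leq C_0\ ,\qquad
\sup_{t\leq T}\|(\rho,u,\theta)\|_{W^{1,4}}+\int_0^T\|(u,\theta)\|_{W^{2,4}}^2\,dt\leq C_0\ .$$
\end{theorem}

\noindent\textbf{Remark 1:} Large ratios of bulk to shear viscosity do occur, for example in carbon dioxide \cite{PJ}, but we have not computed $\Lambda$. Our proof does not cover the exponent $\alpha=1/2$ or the variable conductivity used in \cite{Tar}. It also does not cover small $\lambda$ or moderate $\gamma$.

\medskip
As in \cite{VK}, we estimate everything by powers of $\sup\rho$ and bound the density last. These powers must not depend on $\gamma$. We therefore have to control a fluid that is almost incompressible on one rough set and freely compressible on its complement. Three observations make this possible.

First, we add the quantity $\int\rho\dot\theta^2/\theta$, a Fisher information in the time variable, to Hoff's energy $\int\rho|\dot u|^2$ \cite{Hoff}. The term produced by $\dot\mu$ then cancels against the derivative of the viscous heating.

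Second, the errors that remain are quartic in $\nabla u$ and are weighted by the temperature. Tarfulea's device of substituting the heat equation for $\Delta\mu$ produces a good quartic term. We use it at a fixed time, on cubes chosen by a stopping rule. On any cube, either $\theta$ behaves like a Muckenhoupt weight or the strain is controlled by $\rho\dot\theta$ and the thermal pressure. No hypothesis on the weight is therefore needed.

Third, the elastic pressure is treated according to the sign of $e$. Under compression it is dominated by the effective viscous flux. Under expansion it yields a dissipation $\gamma^2Pe^3$, which absorbs the last errors when \eqref{cond} holds.

Section 2 contains the thermodynamic bounds, Section 3 the estimates at a fixed time, and Section 4 the energy estimate. Both theorems are proved in Section 5.

\section{Thermodynamic Bounds}

Fix a solution as in Theorem \ref{thm-bound}. Unmarked integrals are over $\TT^3$, and $\|\cdot\|_n$ is the norm of $L^n(\TT^3)$. Put
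$$L=(\partial_ju_i)_{ij}=D+W\ ,\qquad J=\tr L^2-e^2=\dv(Lu-eu)\ ,\qquad f=\rho\dot u\ ,\qquad w=\dot\theta/\theta\ ,$$
$$\nu=(2+\lambda)\mu\ ,\qquad F=\nu e-p-P\ ,\qquad\tau=2\mu(D-e\Id)\ ,\qquad g=\frac{\rho|\dot\theta|}{\mu}+\frac{p^2}{\mu^2}\ .$$
The function $F$ is the effective viscous flux of \cite{Hoff,Lions}. We have $\sigma=\tau+F\Id$, so
\begin{equation}
\dv\tau+\nabla F=f\ .\label{stokes}
\end{equation}
With $\cR=\nabla^2\Delta^{-1}$, split $F=F_1+F_2$, where $F_2=-\cR:\tau$ and $\nabla F_1=\cR f$.

Since $|pe|\leq\frac12\mu Q+\frac12p^2/\mu$, equation \eqref{heat} implies
\begin{gather}
\tfrac12\mu Q\leq\rho\dot\theta+\tfrac12p^2/\mu-\Delta\theta\ ,\label{super}\\
\tfrac12\mu Q-\mu g\leq-\Delta\theta\leq2\mu(Q+g)\ .\label{ell}
\end{gather}
Let $\phi$ be Lipschitz, and either periodic or compactly supported. Integration by parts and Young's inequality give
\begin{equation}
-\int\phi^2\theta^{-m}\Delta\theta\leq\frac1m\int\theta^{1-m}|\nabla\phi|^2\qquad(m>0)\ .\label{picone}
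\end{equation}
In particular,
\begin{equation}
\int\phi^2Q\leq2\int\phi^2g+6\int\theta^{1-\alpha}|\nabla\phi|^2\ .\label{hardy}
\end{equation}

We will follow four functions of time,
\begin{align*}
E&=1+\int\big(\mu Q+|\nabla\theta|^2/\theta\big)\ ,\qquad\qquad Y=1+\int\rho\big(|\dot u|^2+\theta w^2\big)\ ,\\
H&=\int\big(\mu(2|\dot D|^2+\lambda\dot e^2)+\mu Qw^2+\theta|\nabla w|^2+\gamma^2Pe_+^3\big)\ ,\\
Z&=\int\big(\mu Q^2+\theta^{-2-\alpha}|\nabla\theta|^4+\theta^{1-2\alpha}|\nabla F|^2+F^2Q/\mu\big)\ ,
\end{align*}
where $e_\pm=\max(\pm e,0)$. With suprema taken over $\TT^3\times[0,T]$, we also define the finite numbers
$$R=\max(2,\sup\rho)\ ,\qquad M=\max(1,\sup\theta)\ ,\qquad\Pi=M^{1-\alpha}+\sup|u|^2\ ,$$
$$X=\sup Y+\int_0^T(H+Z)\,dt\ ,\qquad\Xi=MXR^\gamma\ .$$

\noindent\textbf{Two kinds of constants.} The letters $C,c$ denote positive constants that depend only on $\alpha$. We write $A\lesssim B$, or $A=O(B)$, if for every $\epsilon>0$
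$$|A|\leq C'R^N\,\Xi^\epsilon B\ ,$$
where \emph{$N$ depends only on $\alpha$ and $\epsilon$}, while $C'$ may also depend on $T_0$, the data and all the parameters. Our goal is $\Xi\lesssim1$, which bounds $R$ if $\gamma$ is large. We often use that $A\lesssim A^sB$, with $s<1$ fixed, implies $A\lesssim B^{1/(1-s)}$. A term that is linear in $A$ is absorbed only when its coefficient is explicitly small.

\begin{proposition}[Initial bounds on energy and temperature]\label{prop-init}
The integrals $\int\rho$ and $\int\big(\frac12\rho|u|^2+\rho\theta+\frac{P}{\gamma-1}\big)$ are conserved, $1/\theta\lesssim1$, and $\int_0^TE\,dt\lesssim1$. At each time,
\begin{gather}
\|\theta\|_3+\|L\|_2^2+\int p^2/\mu\lesssim E\lesssim Y^{1/2}\ ,\qquad\int\frac{(\mu g)^2}{\rho\theta}\lesssim Y\ ,\label{basic}\\
\|g\|_2^2\lesssim M^{1-2\alpha}Y\ ,\qquad\|\mu g\|_2^2\lesssim MY\ ,\qquad\|g/\mu\|_2^2\lesssim Y\ ,\label{gb}\\
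\|F_1\|_1^2+\|F_2\|_2^2\lesssim M^\alpha E\ ,\qquad\|\nabla F_1\|_2^2\leq\|f\|_2^2\lesssim Y\ .\label{Fb}
\end{gather}
\end{proposition}

\begin{proof}
The conservation laws follow by integrating the equations. By \eqref{super}, $m(t)=\min\theta(\cdot,t)$ satisfies $m'\geq-\frac12a^2Rm^{2-\alpha}$ almost everywhere, so $1/\theta\lesssim1$. Conservation of mass and the Poincar\'e-Sobolev inequality give
\begin{equation}
\|\phi\|_6\lesssim\|\nabla\phi\|_2+\int\rho|\phi|\ .\label{poinc}
\end{equation}
Fix $r\in(4/3-\alpha,1)$ and let $E_r=1+\int(\mu Q+\theta^{r-2}|\nabla\theta|^2)$. Then $\|\theta\|_{3r}^r\lesssim E_r$ by \eqref{poinc}. Interpolation with $\int\rho\theta$ yields
$$\int p^2/\mu\lesssim\int\rho\theta^{2-\alpha}\lesssim E_r^{3(1-\alpha)/(3r-1)}\ ,$$
and the last exponent is less than one. Multiplying \eqref{super} by $1+\theta^{r-1}$, we therefore find
$$\frac{1-r}2E_r\leq\ddt\int\rho\Big(\theta+\frac{\theta^r}r\Big)+O(1)\ .$$
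Hence $\int_0^TE_r\,dt\lesssim1$ and $E_r\lesssim1+\int\rho|\dot\theta|\lesssim Y^{1/2}$. The same bounds hold for $E$, since $E\leq M^{1-r}E_r$ and $r$ can be taken close to $1$.

The first part of \eqref{basic} now follows from \eqref{poinc}, Korn's inequality and $E_r\lesssim E$. For the second part, use $\int\rho\theta^{3-2\alpha}\lesssim\|\theta\|_3^{3-3\alpha}\lesssim Y$. It implies \eqref{gb} because $1/4<\alpha<1/2$. Finally, \eqref{Fb} follows from the definitions of $F$, $F_1$ and $F_2$ and the bound on $\int(p+P)$.
\end{proof}

\section{Thermally Weighted Elliptic Estimates}

In this section the time is fixed and functions are extended periodically. For a cube $I$ of side $\ell(I)$, let $sI$ be its concentric dilate and $\av{\cdot}_I$ the average over $I$. Define $k(I)\geq0$ by
$$k(I)^{1-\alpha}=\ell(I)^2\av{g^{7/4}}_{3I}^{4/7}\ .$$
We use the weak Harnack inequality \cite{Tru} in the following form. If $v\geq0$ and $-\Delta v+Vv\geq0$ in $3I$, with $\ell(I)^2\av{|V|^{7/4}}_{3I}^{4/7}\leq1$, then $\av{v^2}_{2I}^{1/2}\leq C\inf_{2I}v$. By \eqref{ell}, it applies to $v=\theta+k$ and $V=k^{\alpha-1}g$ for each $k>k(I)$. Using also \eqref{hardy} with a cutoff, we obtain
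\begin{equation}
\av{\theta^2}_{2I}^{1/2}\leq C\Big(\inf_{2I}\theta+k(I)\Big)\ ,\qquad
\ell(I)^2\av Q_I\leq C\Big(\inf_{2I}\theta+k(I)\Big)^{1-\alpha}\ .\label{harnack}
\end{equation}

The next lemma assumes no bound on $D$ or on $F$.

\begin{lemma}[Local bound]\label{lem-local}
Let $q\in\{4,5\}$ and let $I$ be a unit cube. Suppose that \eqref{stokes} and \eqref{ell} hold in $3I$, that $\inf_{2I}\theta=1$, and that
$$\int_{3I}(g^2+|f|^2)+\int_{2I}(\lambda e^2)^{q/2}\leq1\ .$$
Then, with $C_1=C_1(\alpha)$,
$$\sup_I\theta+\int_I\big(|D|^q+|\nabla\theta|^4+|\nabla F|^2\big)\leq C_1\ .$$
\end{lemma}

\begin{proof}
By \eqref{harnack}, $\int_{2I}\mu^4\leq\int_{2I}\theta^2\leq C$. Let $I'=\frac32I$. Testing \eqref{ell} with a cutoff gives $\int_{I'}\mu Q\leq C$. Subtracting an infinitesimal rotation from $u$ does not change $D$, so by Korn's inequality we may assume $\int_{I'}|\nabla u|^2\leq C$.

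Let $z=\nabla\Delta^{-1}(e\mathbf 1_{2I})$, using the Newtonian potential. Then $\nabla z$ is bounded in $L^4\cap L^q$. The field $v=u-z$ is divergence-free in $2I$, and $\int_{I'}|\nabla v|^2\leq C$. Its symmetric gradient $S=D-\nabla z$ satisfies
\begin{equation}
\dv(2\mu S)+\nabla F=\tilde f:=f-2(\nabla z-e\Id)\nabla\mu\ .\label{locstokes}
\end{equation}
Take a cutoff $\eta\in C_c^\infty(I')$ equal to $1$ on $I$, and test \eqref{locstokes} with
$$\curl(\eta^4\curl v)=-\eta^4\Delta v+\nabla\eta^4\times\curl v\ .$$
This eliminates $F$. Using $-2S:\Delta S=2|\nabla S|^2-\Delta|S|^2$ and the pointwise bound $|\nabla^2v|\leq C|\nabla S|$, we get
\begin{equation}
\int\eta^4\mu|\nabla S|^2-\int\eta^4\Delta\mu\,|S|^2\leq C\int\eta^2\mu|\nabla v|^2+C\int\eta^4|\tilde f|^2/\mu\ .\label{cacc}
\end{equation}

Set $A_1=\int\eta^4\theta^{2\alpha-1}|D|^4$ and $A_2=\int\eta^4\theta^{-3}|\nabla\theta|^4$. By H\"older's inequality for $\mu\cdot|\nabla v|\cdot\eta^2|\nabla v|$ with exponents $3,2,6$, the first term on the right of \eqref{cacc} is at most $C(1+\|\eta^2\nabla S\|_{L^2})$. The second is at most $C(1+A_2^{1/2})$, because $\theta\geq1$ and $\alpha<1/2$. On the left, concavity of $\theta^\alpha$ and \eqref{ell} give $-\Delta\mu\geq\alpha\theta^{2\alpha-1}(|D|^2-g)$. Thus
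$$-\Delta\mu\,|S|^2\geq\frac\alpha4\theta^{2\alpha-1}|D|^4-C(g^2+|\nabla z|^4)\ ,$$
and so
\begin{equation}
\int\eta^4\mu|\nabla S|^2+A_1\leq C(1+A_2^{1/2})\ .\label{A1}
\end{equation}

To bound $A_2$ we localize an inequality familiar from the study of Fisher information (see \cite{JM}). Let
$$y=\sqrt\theta\ ,\qquad V=\frac{|\nabla y|^2}y\ ,\qquad\mathcal H=\nabla^2y-\frac{\nabla y\otimes\nabla y}y\ ,\qquad m=\frac{\Delta\theta}{2y}=\Delta y+V\ .$$
Direct computation gives
$$\dv(\mathcal H\nabla y-\Delta y\nabla y)=|\mathcal H|^2-m\Delta y\ ,\qquad2V=m-\tr\mathcal H\ .$$
The second identity shows that $V+|\Delta y|\leq C(|m|+|\mathcal H|)$. Integrating the first against $\eta^4$, we then find
$$\int\eta^4V^2\leq C\int\eta^4m^2+C\int\eta^2yV\ .$$
By Young's inequality and \eqref{ell}, $A_2\leq C\int\eta^4|\Delta\theta|^2/\theta+C\leq C(A_1+1)$. Hence both sides of \eqref{A1} are bounded.

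It follows that $\theta^{1/4}$ is bounded in $W^{1,4}(I)\subset L^\infty(I)$ and that $S$ is bounded in $H^1(I)\subset L^6(I)$. This controls $\theta$, $\nabla\theta$ and $D=S+\nabla z$. Equation \eqref{locstokes} then controls $\nabla F$.
\end{proof}

\begin{proposition}[The divergence controls the strain]\label{prop-ell}
At each time,
\begin{gather}
\int\big(\mu Q^2+\theta^{-2-\alpha}|\nabla\theta|^4+\theta^{1-2\alpha}|\nabla F|^2\big)\leq C\int\mu\lambda^2e^4+O(M^{1-\alpha}Y)\ ,\label{E4}\\
\int\mu^4|D|^5\leq C\lambda^{5/2}\int\mu^4|e|^5+O\big((MY)^9\big)\ .\label{E5}
\end{gather}
\end{proposition}

\begin{proof}
We use a stopping rule of Fefferman-Phong type \cite{Fef}. Relations \eqref{stokes} and \eqref{ell} are preserved if lengths are divided by $s$ and $(\theta,u,F,f,g)$ is replaced by
\begin{equation}
\big(A^{-1}\theta,\ A^{\frac{\alpha-1}2}u,\ sA^{-\frac{1+\alpha}2}F,\ s^2A^{-\frac{1+\alpha}2}f,\ s^2A^{\alpha-1}g\big)\ .\label{scale}
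\end{equation}
Let $q\in\{4,5\}$ and $c_0=1/(2C_1)$. For each $A\in2^{\mathbb Z}$ such that $\Omega_A=\{A\leq\theta<2A\}$ is nonempty, put
$$\Psi=(A^{\alpha-1}\lambda e^2)^{q/2}\mathbf 1_{\{\theta\geq c_0A\}}\ ,\qquad\Phi=A^{2\alpha-2}g^2+A^{-1-\alpha}|f|^2\ .$$
For $x\in\Omega_A$, let $I_s$ be the cube of side $s$ centered at $x$. Let $s(x)$ be the largest $s\leq1/3$ with
\begin{equation}
s^{q-3}\int_{3I_s}\Psi+s\int_{3I_s}\Phi\leq\epsilon_0\ .\label{stop}
\end{equation}

The function $m(s)=\inf_{2I_s}\theta$ is continuous, and $m(0)\geq A$. Suppose $s\leq s(x)$ and $m(s)\geq c_0A$. If $\epsilon_0=\epsilon_0(\alpha)$ is small, Lemma \ref{lem-local} applies after the rescaling \eqref{scale} with amplitude $m(s)$. It gives $A\leq\theta(x)\leq C_1m(s)$, that is, $m(s)\geq2c_0A$. By continuity, the lemma applies for all $s\leq s(x)$.

By Besicovitch's theorem, $\Omega_A$ is covered by stopped cubes $I_i$, of sides $s_i$, with bounded overlap. On each of them $\theta$ is comparable to $A$. By the lemma, $I_i$ contributes at most $CA^{2-\alpha}s_i^{-1}$ to the left side of \eqref{E4} if $q=4$. It contributes at most $CA^{(5+3\alpha)/2}s_i^{-2}$ to the left side of \eqref{E5} if $q=5$.

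To sum these bounds we claim that, for bounded $h\geq0$ and $j\in\{1,2\}$,
\begin{equation}
\sum\Big\{s_i^{-j}:\ s_i^j\int_{3I_i}h\geq\epsilon_0/2\Big\}\leq C\int h\ .\label{count}
\end{equation}
Call a dyadic cube $K$ heavy if $\ell(K)^j\int_Kh\geq c\epsilon_0$. If $c$ is small, each $3I_i$ in the sum meets a heavy cube with side in $(s_i/2,s_i]$. Each heavy cube arises in this way a bounded number of times. Since $h$ is bounded, every heavy cube contains a minimal one. The sum of $\ell^{-j}$ over a minimal heavy cube $K$ and its ancestors is at most $2\ell(K)^{-j}\leq C\int_Kh$. Minimal heavy cubes are disjoint, so \eqref{count} follows.

Let $q=4$. If $s_i<1/3$, then equality holds in \eqref{stop}. By \eqref{count} with $h=\Psi+\Phi$, these cubes contribute at most
$$C\int\big(A^\alpha\lambda^2e^4\mathbf 1_{\{\theta\geq c_0A\}}+A^\alpha g^2+A^{1-2\alpha}|f|^2\big)\ .$$
The cubes with $s_i=1/3$ contribute at most $CA^{2-\alpha}$, and they occur only if $A\leq C\|\theta\|_1\lesssim Y^{1/2}$. All the sums over $A\leq M$ are geometric, so \eqref{E4} follows from \eqref{gb} and \eqref{Fb}.

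Let $q=5$. By \eqref{count}, the cubes for which the first term of \eqref{stop} is at least $\epsilon_0/2$ contribute at most $CA^{4\alpha}\int_{\{\theta\geq c_0A\}}(\lambda e^2)^{5/2}$. The other cubes have $1/s_i\lesssim MY$ and bounded total volume, so they contribute $O(A^{(5+3\alpha)/2}(MY)^5)$. Summing over $A$ gives \eqref{E5}.
\end{proof}

We also need weighted bounds for singular integrals, although $\mu$ is not known to be a Muckenhoupt weight with a controlled constant. Call a cube \emph{good} if $k(I)\leq\inf_{2I}\theta$, and \emph{bad} otherwise. Let $\mathcal M$ be the uncentered maximal operator and $G=(\mathcal Mg^{7/4})^{4/7}$, so that $\|G\|_2\leq C\|g\|_2$. By \eqref{harnack},
\begin{equation}
\av\theta_I\leq C\inf_I\theta\quad\text{if $I$ is good}\ ,\qquad\av Q_I\leq C\inf_IG\quad\text{if $I$ is bad}\ .\label{dich}
\end{equation}
If $I$ is bad, $2I\subset2I'$ and $3I\subset3I'$, then $k(I')\geq k(I)$, so $I'$ is bad.

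A family $\mathcal S$ of cubes in $\TT^3$, with sides at most $1$, is \emph{sparse} if there are sets $E_I\subset I$ with $|E_I|\geq c|I|$ and $\sum\mathbf 1_{E_I}\leq C$. Write $\cA h=\sum_{I\in\mathcal S}\av{|h|}_I\mathbf 1_I$. We use the sparse domination theorem \cite{Lac,Ler}: if $\mathcal K$ is a Fourier multiplier whose symbol is smooth and homogeneous of degree zero away from the origin, then for every smooth $h$ there is a sparse family with $|\mathcal Kh|\leq C_{\mathcal K}\cA h$ almost everywhere. On the torus this follows from the Euclidean theorem applied to the localized kernel. The rest of the kernel and the cubes of side larger than $1$ contribute at most $C\|h\|_1$, which is the term belonging to a period cube.

Split $\cA=\cA_g+\cA_b$ according to good and bad cubes.

\begin{proposition}[Weighted Korn inequality]\label{prop-korn}
The operator $\cA_g$ is bounded on $L^n(\mu^s)$ for $1<n<\infty$ and $0\leq s\leq1$, and on $L^5(\mu^{-1})$, with norms depending only on $n$ and $\alpha$. Moreover $|L|^2+|\cR J|\leq G_1+G_2$, where
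\begin{equation}
\int\mu G_1^{n/2}\leq C\int\mu|D|^n\quad(n=3,4)\ ,\qquad\int\mu G_2^2\lesssim M^{1-\alpha}Y\ .\label{korn}
\end{equation}
\end{proposition}

\begin{proof}
Let $h,\phi\geq0$, and let $r$ be the exponent conjugate to $2n$. On a good cube, H\"older's inequality, \eqref{dich} and $2\alpha s\leq1$ give $\av{\mu^{s/n}\phi}_I\leq C\av{\phi^r}_I^{1/r}\inf_I\mu^{s/n}$. Therefore
$$\int\mu^{s/n}\phi\,\cA_gh\leq C\sum_I|E_I|\av{\mu^{s/n}h}_I\av{\phi^r}_I^{1/r}\leq C\int\mathcal M(\mu^{s/n}h)\,(\mathcal M\phi^r)^{1/r}\ .$$
Since $r<n'$, this proves the bound on $L^n(\mu^s)$. With $s=0$, the same argument bounds $\cA$ on $L^n$. The bound on $L^5(\mu^{-1})$ is dual to the one on $L^{5/4}(\mu^{1/4})$.

Because $\Delta u=2\dv D-\nabla\tr D$, sparse domination gives $|L|\leq L_1+L_2$, with $L_1=C\cA_gD$ and $L_2=C\cA_bD$. By \eqref{dich}, $L_2\leq C\cA(G^{1/2})$, so $\|L_2\|_4^2\leq C\|g\|_2$.

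Let $I$ be any bad cube. A good cube that meets $I$ has side less than $3\ell(I)$, so it lies in the bad cube $7I$. The $L^2$ bound for $\cA$ and \eqref{dich} then give
$$\av{L_1^2}_I\leq C\av{|D|^2}_{7I}\leq C\av G_I\ .$$
Now dominate $\cR J$ by a second sparse operator $\cA'$. Since $|J|\leq C(L_1^2+L_2^2)$, we may take
$$G_1=CL_1^2+C\cA'_g(L_1^2)\ ,\qquad G_2=CL_2^2+C\cA'(G+L_2^2)\ .$$
The first bound in \eqref{korn} follows from the weighted bounds just proved. The second follows from $\|G_2\|_2\leq C\|g\|_2$ and \eqref{gb}.
\end{proof}

\section{The Energy Estimate}

We first show that the temperature and the velocity are small compared with the natural powers of $X$. Define
$$\Gamma_i=\int\frac{F_i^2}{\mu^2}\Big(2\rho\dot\theta+\frac{p^2}\mu\Big)\quad(i=1,2)\ ,\qquad
\delta=\frac12-\max\Big(\frac{2-2\alpha}{3-\alpha},\frac3{4+6\alpha}\Big)\ .$$
Note that $\delta>0$ because $\alpha>1/3$.

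\begin{proposition}[Bounds on amplitudes]\label{prop-amp}
If $\Lambda(\alpha)$ is large enough, then
\begin{gather}
Z\leq C\lambda\int Pe_+^3+4(\Gamma_1+\Gamma_2)+O(M^{1-\alpha}Y)\ ,\label{Zmain}\\
Z\lesssim\int P^4+(MY)^{3/2}\ ,\label{Zcrude}\\
\sup_t\int\mu Q^{3/2}\leq O(1)+C\Big(X\int_0^TZ\,dt\Big)^{1/2}\ ,\label{cubic}\\
\Pi\lesssim X^{1/2-\delta}\ .\label{Pi}
\end{gather}
\end{proposition}

\begin{proof}
Multiply \eqref{super} by $2F_i^2\theta^{-2\alpha}$ and use \eqref{picone}. This gives
$$\int F_i^2Q/\mu\leq\Gamma_i+3\int\theta^{1-2\alpha}|\nabla F_i|^2\ .$$
Since $F_2=F-F_1$, estimates \eqref{Fb} and \eqref{E4} imply
\begin{equation}
Z\leq C\int\mu\lambda^2e^4+2(\Gamma_1+\Gamma_2)+O(M^{1-\alpha}Y)\ .\label{Zpre}
\end{equation}
The definition of $F$ shows that
\begin{equation}
\nu|e|+P\leq|F|\quad\text{where }e\leq0\ ,\qquad\nu e\leq|F|+p+P\quad\text{where }e>0\ .\label{sign}
\end{equation}
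Thus $\mu\lambda^2e^4\leq\lambda|e|^3(|F|+p)+\lambda Pe_+^3$. By Young's inequality and $p^4/\mu^3\leq\mu g^2$,
$$\int\mu\lambda^2e^4\leq\frac C\lambda\int\frac{F^2Q}\mu+C\int\mu g^2+C\lambda\int Pe_+^3\ .$$
Insert this in \eqref{Zpre}. For large $\lambda$ the first term contributes at most $Z/2$, which proves \eqref{Zmain}.

By \eqref{gb}, $|\Gamma_i|\lesssim\|F_i\|_4^2Y^{1/2}$. Also $\|F_1\|_4^2\lesssim M^\alpha Y$ and $\|F_2\|_4^2\leq CM^{3\alpha/2}Z^{1/2}$, while $\int Pe_+^3\lesssim\|P\|_4Z^{3/4}$. This gives \eqref{Zcrude}. In particular $Z\lesssim\Xi^4$.

Next, by the Cauchy-Schwarz inequality,
$$\ddt\int\mu Q^{3/2}=\int\mu(\alpha w+e)Q^{3/2}+3\int\mu Q^{1/2}(2D:\dot D+\lambda e\dot e)\leq C(HZ)^{1/2}+CZ\ ,$$
and \eqref{cubic} follows.

We turn to $M$. By \eqref{cubic}, $\|\mu Q\|_{3/2}\lesssim M^{\alpha/3}X^{2/3}$, and we also have $\|\mu Q\|_2\lesssim\Xi^3$. Interpolating to an exponent slightly above $3/2$ costs an arbitrarily small power of $\Xi$. Green's formula on the ball $B$ of radius $s=X^{-1/4}$ about $x$, together with \eqref{ell}, \eqref{basic} and \eqref{gb}, therefore gives
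$$\theta(x)\leq\frac Cs\|\theta\|_3+C\int_B\frac{\mu(Q+g)}{|x-y|}\,dy\lesssim X^{3/4}+M^{\alpha/3}X^{2/3}+M^{1/2}X^{3/8}\ .$$
Since $3/4<2/(3-\alpha)$, we conclude that $M\lesssim X^{2/(3-\alpha)}$.

It remains to bound $u$. Fix a large even integer $k$, and let $B_k=\int|u|^k|L|^2$. Multiply the identity $|D|^2-|W|^2-e^2=\dv(Lu-eu)$ by $|u|^k$ and integrate. Writing $Du$ and $Wu$ for matrix-vector products, we get
$$\int|u|^k|W|^2+k\int|u|^{k-2}|Wu|^2=\int|u|^k(|D|^2-e^2)+k\int|u|^{k-2}\big(|Du|^2-e\,u\cdot Du\big)\ .$$
So $B_k\lesssim\int|u|^kQ$. Now use \eqref{hardy} with $\phi=|u|^{k/2}$, then H\"older's inequality, \eqref{basic} and the bound on $\int\rho\theta$:
$$B_k\lesssim Y^{1/2}\Big(\int\rho|u|^{k/\alpha}\Big)^\alpha+M^{1-\alpha}B_k^{1-2/k}E^{2/k}\ .$$
Let $U_k=\|u\|_{3k+6}^{k+2}$. Interpolation with the kinetic energy gives $\int\rho|u|^n\lesssim U_k^{3(n-2)/(3k+4)}$ for $2\leq n\leq3k+6$. Taking $n=(k+2)/2$ and $\phi=|u|^n$ in \eqref{poinc}, we find $U_k\lesssim1+B_k$. Taking $n=k/\alpha$, we then find
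$$U_k\lesssim1+B_k\lesssim Y^{\frac{3k+4}{8+12\alpha}}+M^{\frac{(1-\alpha)k}2}E\ .$$
Hence $\|u\|_{3k+6}^2\lesssim X^{3/(4+6\alpha)}+M^{1-\alpha}X^{1/(k+2)}$. By Korn's inequality, $\|u\|_{W^{1,4}}\lesssim1+Z^{1/4}\lesssim\Xi$. Interpolating between these two bounds, with $k$ large in terms of $\epsilon$, gives $\sup|u|^2\lesssim X^{3/(4+6\alpha)}+M^{1-\alpha}$. This proves \eqref{Pi}.
\end{proof}

\begin{proposition}[Bound on the acceleration]\label{prop-X}
If $\Lambda(\alpha)$ is large enough, then $X+M+\Pi\lesssim1$.
\end{proposition}

\begin{proof}
\emph{Step 1: Differentiated equations.} We use $\ddt\int h=\int(\dot h+eh)$ and $\nabla\dot u=\dot L+L^2$. For any vector field $j$,
\begin{equation}
(\dv j)^{\textstyle\cdot}+e\dv j=\dv(\dot j+ej-Lj)\ .\label{piola}
\end{equation}
Applied to \eqref{mom} and \eqref{heat}, with $\mathcal Q=\mu Q-pe$, this gives
\begin{align}
\rho\ddot u&=\dv(\dot\sigma+e\sigma-\sigma L^T)\ ,\label{uu}\\
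\rho\ddot\theta&=\dv\big(\nabla\dot\theta+(e\Id-2D)\nabla\theta\big)+\dot{\mathcal Q}+e\mathcal Q\ .\label{tt}
\end{align}
Apply $\Delta^{-1}\dv$ to \eqref{uu}. Since $\rho\ddot u=\partial_tf+\dv(f\otimes u)$, and $\cR:(FW)=0$, we obtain
\begin{equation}
\dot F_2=-\cR:\Sigma+\big(\cR:(f\otimes u)-u\cdot\nabla F_1\big)-\int eF\ ,\qquad\Sigma=\dot\tau+e\sigma-\tau L^T-FD\ .\label{F2dot}
\end{equation}
The large term $\dot P$ does not appear here. The expression in parentheses has $L^2$ norm $O((\Pi Y)^{1/2})$.

The errors below are measured by
$$\cW=Z+\int\mu\big(|L|^4+|\cR J|^2\big)+\int\frac{p^2}\mu(w^2+e^2)\ .$$
By \eqref{korn}, \eqref{gb} and $p^2e^2/\mu\leq\mu gQ$, we have
\begin{equation}
\cW\leq CZ+O(\Pi Y)\ .\label{W}
\end{equation}
The definitions and Korn's inequality give
\begin{equation}
\int\frac{|\sigma|^2|D|^2}\mu\leq CZ\ ,\qquad\int\frac{|\dot\tau|^2+|\Sigma|^2}\mu\leq C(H+\cW)\ ,\qquad\|\nabla\dot u\|_2^2+\|L\|_4^4\lesssim H+\cW\ .\label{aux}
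\end{equation}
Finally, using the divergence form of $J$ for the second statement,
\begin{equation}
\int\sigma:L^2=\int\tau:(L^2-\cR J)+\int Fe^2+\int F_1J\ ,\qquad\int F_1J=O\big((\Pi YE)^{1/2}\big)\ .\label{sL2}
\end{equation}

\medskip
\emph{Step 2: The time integral of $Y$.} We claim that
\begin{equation}
\int_0^TY\,dt\lesssim X^{1/2}\ .\label{intY}
\end{equation}
Multiplying \eqref{heat} by $w$ gives $\int\rho\theta w^2\lesssim(EH)^{1/2}$. Multiplying \eqref{mom} by $\dot u$, and using $\dot P=-\gamma Pe$, gives
$$\int\rho|\dot u|^2=\ddt\int Pe+(\gamma-1)\int Pe^2+\int p\dot e-\int\mu(2D:\dot D+\lambda e\dot e)-\int\sigma:L^2\ .$$
Since $P\leq|F|+\nu|e|$, it follows from \eqref{W} and \eqref{sL2} that every term after the first is $O\big(E^{1/2}(H+Z+\Pi Y)^{1/2}\big)$. Multiplying \eqref{mom} by $u$ shows that $\int Pe=\int(f\cdot u+\mathcal Q)=O(Y^{1/2})$. Therefore
$$\int_0^TY\,dt\lesssim X^{1/2}+\Big(\Pi\int_0^TY\,dt\Big)^{1/2}\ ,$$
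and \eqref{intY} follows from \eqref{Pi}. In particular, $\int_0^T\Pi Y\,dt\lesssim X^{1-\delta}$.

\medskip
\emph{Step 3: The time integral of $Z$.} We claim that
\begin{equation}
\int_0^TZ\,dt\leq\frac{C\lambda}{\gamma^2}X+O(X^{1-\delta/10})\ .\label{intZ}
\end{equation}
In view of \eqref{Zmain} and $\gamma^2\int Pe_+^3\leq H$, we only need to integrate $\Gamma_1$ and $\Gamma_2$. By \eqref{Fb} and $M^\alpha\leq\Pi$,
$$\|F_1\|_4^2\leq\|F_1\|_1^{1/5}\|F_1\|_6^{9/5}\lesssim(\Pi E)^{1/10}(Y+\Pi E)^{9/10}\ .$$
Hence $\int_0^T|\Gamma_1|\,dt\lesssim X^{1/2}\,\Pi^{1/10}X^{9/20}\lesssim X^{1-\delta/10}$.

For $\Gamma_2$ we integrate by parts in time, using
$$\Gamma_2=\frac2{1-2\alpha}\Big(\ddt\int\rho\theta^{1-2\alpha}F_2^2-2\int\rho\theta^{1-2\alpha}F_2\dot F_2\Big)+\int\frac{p^2F_2^2}{\mu^3}\ .$$
We have $\|F_2\|_2^2\lesssim M^\alpha E$. By \eqref{F2dot}--\eqref{aux}, $\|\dot F_2\|_2^2\lesssim M^\alpha(H+Z+\Pi Y)$. Thus
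$$\int_0^T\Gamma_2\,dt\lesssim M^{1-\alpha}X^{1/2}+M^{2-2\alpha}\lesssim X^{1-\delta}\ ,$$
which proves \eqref{intZ}.

\medskip
\emph{Step 4: The cancellation.} Write $\mathrm{Err}$ for any quantity bounded in absolute value by
$$\big(C\cW^{1/2}+O((\Pi Y)^{1/2})\big)(H+\cW)^{1/2}\ .$$
Multiplying \eqref{uu} by $\dot u$ gives
$$\frac12\ddt\int\rho|\dot u|^2=-\int(\dot\sigma+e\sigma):(\dot D+L^2)+\int\sigma:(\dot LL+L^3)\ .$$
We have no weighted bound on $\dot W$. However, $\sigma$ commutes with $D$, and therefore
$$\sigma:\dot LL=\tfrac12\sigma:(L^2)^{\textstyle\cdot}+\mu\dot D:(WD-DW)\ .$$
Also $\sigma:W^3=0$, so $|\sigma:L^3|\leq C|\sigma||D||L|^2$. Moving the derivative off $L^2$ and using \eqref{aux}, we get
\begin{equation}
\frac12\ddt\int\big(\rho|\dot u|^2-\sigma:L^2\big)+\int\dot\sigma:\dot D+\frac32\int\dot F(e^2+J)=\mathrm{Err}\ .\label{id1}
\end{equation}

By \eqref{F2dot}, \eqref{aux} and $\int J=0$, we have $\int\dot F_2J=\mathrm{Err}$. For $F_1$, apply \eqref{piola} to $j=Lu-eu$, and note that
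$$\dv\big((L-e\Id)\dot u\big)=\dv\big((\nabla\dot u-\dv\dot u\Id)u\big)\ .$$
This gives $\dot J+eJ=\dv\xi$ with $|\xi|\leq C|u|(|\nabla\dot u|+|L|^2)$. Hence
$$\int\dot F_1J=\ddt\int F_1J+\int\nabla F_1\cdot\xi=\ddt\int F_1J+\mathrm{Err}\ .$$

Next, $\dot\mu=\alpha\mu w$, $\dot p=p(w-e)$ and $\dot F=\nu(\dot e+\alpha we)-\dot p+\gamma Pe$. With $\mathcal C=\int\mu w(2D:\dot D+\lambda e\dot e)$, it follows that
$$\int\dot\sigma:\dot D+\frac32\int\dot Fe^2=\int\mu(2|\dot D|^2+\lambda\dot e^2)+\alpha\,\mathcal C+\gamma\int P\Big(e\dot e+\frac32e^3\Big)+\mathrm{Err}\ .$$
The part of the pressure term coming from $\{e>0\}$ equals
$$\frac\gamma2\ddt\int Pe_+^2+\frac{\gamma(\gamma+2)}2\int Pe_+^3\ .$$
By \eqref{sign}, the part coming from $\{e<0\}$ is bounded in absolute value by
$$\gamma\int|F|e_-|\dot e|+\frac{3\gamma}2\int\frac{F^2e^2}\nu\leq\frac\gamma\lambda(HZ)^{1/2}+\frac{3\gamma}{2\lambda^2}Z\ .$$

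We now turn to the temperature. We have $\frac12\ddt\int\rho\theta w^2=\int\rho w\ddot\theta-\frac12\int w^2(\Delta\theta+\mathcal Q)$. When \eqref{tt} is inserted, the terms containing $w^2\Delta\theta$ cancel, because
$$\int w\Delta(\theta w)=-\int\theta|\nabla w|^2+\frac12\int w^2\Delta\theta\ .$$
Moreover,
$$w\big(\dot{\mathcal Q}+e\mathcal Q-\tfrac12w\mathcal Q\big)=\big(\alpha-\tfrac12\big)\mu Qw^2+2\mu w(2D:\dot D+\lambda e\dot e)+\mu weQ-pw\dot e-\tfrac12pew^2\ .$$
The last three terms integrate to $\mathrm{Err}$. So does $\nabla w\cdot(e\Id-2D)\nabla\theta$, since $\int|D|^2|\nabla\theta|^2/\theta\leq Z$. Thus
\begin{equation}
\frac12\ddt\int\rho\theta w^2+\int\theta|\nabla w|^2+\Big(\frac12-\alpha\Big)\int\mu Qw^2=2\,\mathcal C+\mathrm{Err}\ .\label{id2}
\end{equation}

Adding $\alpha/2$ times \eqref{id2} to \eqref{id1} eliminates $\mathcal C$. By Young's inequality and \eqref{W},
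\begin{equation}
\ddt\mathcal Y+cH\leq C\Big(1+\frac{\gamma^2}{\lambda^2}\Big)Z+O(\Pi Y)\ ,\label{energy}
\end{equation}
where
$$\mathcal Y=\int\Big(\frac12\rho|\dot u|^2+\frac\alpha4\rho\theta w^2+\frac\gamma2Pe_+^2-\frac12\sigma:L^2+\frac32F_1J\Big)\ .$$

\medskip
\emph{Step 5: Absorption.} Both pressures are positive, so $Fe^2\leq\nu|e|^3\leq3\mu Q^{3/2}$. By \eqref{sL2} and Proposition \ref{prop-korn} with $n=3$,
$$\mathcal Y\geq c(Y-1)-C\int\mu Q^{3/2}-O\big((\Pi YE)^{1/2}\big)\ ,$$
and the last term is $O(X^{1-\delta/2})$. Integrate \eqref{energy}, and use \eqref{cubic}, Young's inequality and \eqref{intZ}. The result is
$$X\leq C\Big(1+\frac{\gamma^2}{\lambda^2}\Big)\int_0^TZ\,dt+O(X^{1-\delta/2})\leq C\Big(\frac\lambda{\gamma^2}+\frac1\lambda\Big)X+O(X^{1-\delta/10})\ .$$
Under \eqref{cond} with $\Lambda$ large, the coefficient of $X$ on the right is at most $1/2$. Hence $X\lesssim1$, and \eqref{Pi} bounds $\Pi$ and $M$.
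\end{proof}

\section{The Density Bound and Global Regularity}

The estimate of Proposition \ref{prop-X} has only the scaling of a bound on $P$ in $L^\infty_tL^3_x$. To go further we use the size of $\lambda$ once more.

\begin{proposition}[Bound on the elastic pressure]\label{prop-P}
If $\Lambda(\alpha)$ is large enough, then $\|P\|_4+Z\lesssim1$ at every time.
\end{proposition}

\begin{proof}
We now know that $p+\|g\|_2+\|\tau\|_2+\|F_1\|_6\lesssim1$. A bad cube of side at most $1$ satisfies $(\inf\theta)^{1-\alpha}\leq C\ell(I)^{1/2}\|g\|_2$, so $1/\ell(I)\lesssim1$. A sparse family therefore contains $O(1)$ bad cubes, and $|F_2|\leq C\cA_g\tau+O(1)$. By Proposition \ref{prop-korn}, \eqref{E5} and $\nu e=F+p+P$,
$$\int\frac{|F|^5}\mu\leq C\int\mu^4|D|^5+O(1)\leq C\lambda^{-5/2}\int\frac{|F|^5+P^5}\mu+O(1)\ .$$
For large $\lambda$ this gives $\int|F|^5/\mu\leq\int P^5/\mu+O(1)$. By Young's inequality,
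$$\ddt\int P^4=-(4\gamma-1)\int\frac{P^4(F+p+P)}\nu\leq\frac{4\gamma-1}{5(2+\lambda)}\int\frac{|F|^5-P^5}\mu\leq O(1)\ .$$
This bounds $\|P\|_4$, and \eqref{Zcrude} then bounds $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-bound}]
Proposition \ref{prop-P}, together with \eqref{ell} and Korn's inequality, gives
$$\|L\|_4+\|F\|_6+\|\nabla\theta\|_6\lesssim1\ .$$
Let $\omega=\curl u$. Equation \eqref{stokes} can be rewritten as
$$\nabla F-\curl(\mu\omega)=f-2(L^T-e\Id)\nabla\mu\ ,$$
and $\dv(\mu\omega)=\omega\cdot\nabla\mu$. By the Calder\'on-Zygmund inequality,
$$h:=1+\|F\|_{W^{1,4}}+\|\mu\omega\|_{W^{1,4}}\lesssim1+\|f\|_4+\|L\|_{12}\ .$$
Interpolating $F$ and $\mu\omega$ between $L^4$ and $L^\infty$, and likewise $P$, we find
$$\|L\|_{12}\leq C(\|e\|_{12}+\|\omega\|_{12})\lesssim h^{2/3}+R^{2\gamma/3}\ .$$
Thus $h\lesssim\|f\|_4+R^{2\gamma/3}$. Here $\int_0^T\|f\|_4^2\,dt\lesssim1$, by \eqref{poinc}, \eqref{W} and \eqref{aux}.

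Along particle paths,
$$\dot P=-\frac{\gamma P(F+p+P)}\nu\leq\frac{\gamma F^2}{4\nu}\ .$$
The Gagliardo-Nirenberg inequality gives $\|F\|_\infty\leq C\|F\|_6^{1/3}h^{2/3}$, so
$$R^\gamma\lesssim1+\int_0^Th^{4/3}\,dt\lesssim R^{8\gamma/9}\ .$$
Therefore $R^\gamma\lesssim1$, and $\Xi\lesssim1$ by Proposition \ref{prop-X}. Taking $\epsilon=1/2$ in the definition of $\lesssim$, we obtain
$$R^\gamma\leq\Xi\leq(C')^2R^{2N}\ ,\qquad N=N(\alpha)\ .$$
Our last requirement is $\Lambda>2N$. Then $\gamma>2N$, so $R$ and $\Xi$ are bounded in terms of $T_0$, the data and the parameters. From now on, $C'$ denotes any constant with that dependence.

We have $\|e\|_\infty+\|\omega\|_\infty\leq C'h$ and $\int_0^Th^2\,dt\leq C'$. In particular, $\rho$ is bounded below. From $\nu e=F+p+P$ and \eqref{mass},
$$\|\nabla^2u\|_4\leq C'(h+\|\nabla\rho\|_4)\ ,\qquad\ddt\|\nabla\rho\|_4\leq C'\big(\|L\|_\infty\|\nabla\rho\|_4+\|\nabla^2u\|_4\big)\ .$$
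The logarithmic inequality of Beale, Kato and Majda \cite{BKM}, applied to the divergence and the curl, reads
$$\|L\|_\infty\leq C(1+\|e\|_\infty+\|\omega\|_\infty)\log(3+\|\nabla^2u\|_4)\ .$$
Thus $y=\log(3+\|\nabla\rho\|_4)$ satisfies $y'\leq C'h^2y$. This bounds $\rho$ in $L^\infty_tW^{1,4}$, and then $u$ in $L^2_tW^{2,4}$. Finally, \eqref{heat} gives
$$\|\Delta\theta\|_4\leq C'\big(1+\|w\|_6+\|L\|_4\|L\|_\infty\big)\ .$$
The right side is bounded in $L^2(0,T)$, by \eqref{poinc} and the bound on $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
We use the classical local theory of symmetric hyperbolic-parabolic systems \cite{VH,Kaw}. For each integer $s\geq4$, data in $H^s$ with positive $\rho$ and $\theta$ have a unique solution in $C_tH^s$. Its time of existence is bounded below in terms of the $H^s$ norm and the lower bounds for $\rho$ and $\theta$. It therefore suffices to show that the bounds of Theorem \ref{thm-bound} control every $H^s$ norm.

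Let $V=(u,\theta)$. After division by $\rho$, equations \eqref{mom} and \eqref{heat} take the form
$$\partial_tV=\dv\big(\mathsf A(\rho,\theta)\nabla V\big)+\mathsf N\ .$$
The principal part is coercive by Korn's inequality. The term $\mathsf N$ is a sum of smooth functions of $(\rho,V)$ multiplied by entries of $\nabla(\rho,V)$ or of $\nabla(\rho,V)\otimes\nabla V$. Put $n_s=1+\|(\rho,V)\|_{H^s}$. Since $(\rho,V)$ is bounded in $W^{1,4}$, the Gagliardo-Nirenberg product and commutator inequalities give, for $|\beta|\leq s$,
\begin{gather*}
\|[\partial^\beta,\mathsf A]\nabla V\|_2+\|\mathsf N\|_{H^{s-1}}\leq C_s(1+\|\nabla V\|_\infty)n_s+C_s\|V\|_{W^{s,4}}\ ,\\
\ddt\|\rho\|_{H^s}\leq C_s\|\nabla V\|_\infty n_s+C_s\|V\|_{H^{s+1}}\ .
\end{gather*}
Moreover $\|V\|_{W^{s,4}}\leq C_s\|V\|_{H^s}^{1/4}\|V\|_{H^{s+1}}^{3/4}$. In the $H^s$ energy estimate, the dissipation therefore absorbs every occurrence of $\|V\|_{H^{s+1}}$, and we are left with
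$$\ddt\|(\rho,V)\|_{H^s}^2\leq C_s(1+\|\nabla V\|_\infty^2)\,n_s^2\ .$$
The coefficient is integrable in time by Theorem \ref{thm-bound}. Hence no Sobolev norm can blow up in finite time, and the smooth solution is global.
\end{proof}

\end{document}
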